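# Dissection with the Fewest Pieces Is Undecidable, Even for Polyominoes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the minimum number of pieces needed to dissect one polygon into another is not computable. There is a fixed integer $k$ such that no algorithm decides whether two hole-free polyominoes of equal area have a common dissection with at most $k$ pieces. This holds whether or not rotations, reflections or curved cuts are allowed. The problem was known to be NP-hard, and its decidability was open. We also show that the optimum cannot be approximated within some constant factor, and that the number of vertices in an optimal dissection has no computable bound. The proof is a reduction from Hilbert's tenth problem.

## 1. Introduction

Any two polygons of equal area have a common dissection, by the Wallace–Bolyai–Gerwien theorem. In their paper on hinged dissections of polyominoes, Demaine, Demaine, Eppstein, Frederickson and Friedman [5] write: "The main problem, then, is to find a dissection with the fewest possible number of pieces." Their question about the existence of hinged dissections was answered by Abbott et al. [1]. The minimization problem has remained poorly understood.

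The strongest previous hardness result is due to Bosboom et al. [3]. They proved that minimizing the number of pieces is NP-hard for simple orthogonal polygons, even to approximate within a factor $1+1/1080-\varepsilon$. Demaine, Kamata and Uehara [6] proved that Dudeney's four-piece dissection of a triangle into a square is optimal for unflipped polygonal pieces. Citing [3], they point out that the existence of a $k$-piece dissection is not known to be decidable, because the number of cut segments has no obvious bound.

We show that it is undecidable. Unlike the classical undecidable tiling problems, this problem concerns a given bounded shape and a fixed number of pieces.

### Definitions and results

A *region* is a nonempty compact connected subset of the plane that is the closure of its interior. Sets *partition* $P$ if their union is $P$ and their pairwise intersections have area zero.

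A *$k$-piece dissection* of $P$ into $Q$ consists of regions $A_1,\dots,A_k$ that partition $P$, and isometries $g_i$ such that the sets $g_iA_i$ partition $Q$. It is *plain* if every $A_i$ is a simple polygon with axis-parallel edges and every $g_i$ is a translation. A polyomino is *simple* if it is a simple polygon.

**Theorem 1.** For every recursively enumerable set $S\subseteq\{2,3,\dots\}$ there is a positive integer $\kappa$ with the following property. Fix an integer $e\ge0$ and put $k=(3e+1)\kappa+1$. There is a computable map from integers $a\ge2$ to pairs $(P_a,Q_a)$ of simple polyominoes of equal area such that:

1. If $a\in S$, there is a plain $k$-piece dissection of $P_a$ into $Q_a$.
2. If $a\notin S$, there is no dissection of $P_a$ into $Q_a$ with at most $k+e$ pieces.

The main case is $e=0$.

**Corollary 2.** There are constants $k$ and $\varepsilon>0$ such that the following statements hold for pairs of simple polyominoes of equal area. The permitted motions may be translations, orientation-preserving isometries, or all isometries.

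- **(a)** It is undecidable whether a dissection with at most $k$ pieces exists.
- **(b)** Let OPT be the minimum number of pieces. For no constant $C$ is there an algorithm that always returns a number between OPT and $(1+\varepsilon)\mathrm{OPT}+C$.

Both statements hold for polygonal pieces and for arbitrary regions. When the pieces are required to be simple polygons, we also have:

- **(c)** The problem in (a) is complete for the recursively enumerable sets.
- **(d)** There is no computable $f$ such that every pair of $n$-ominoes with $\mathrm{OPT}\le k$ has an optimal dissection with at most $f(n)$ vertices.
- **(e)** If ZFC is consistent, there is a pair for which "$\mathrm{OPT}>k$" is true but not provable in ZFC.

### Outline

A real variable is represented by the distance that a long piece slides between the two assemblies. Integers enter through staircase cuts. A staircase of height $1$ and width $c$, with $n$ equal steps, matches itself after a shift by $1/n$ vertically and $c/n$ horizontally. This supplies both integrality and multiplication, and the number of pieces does not depend on $n$.

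Section 2 puts Diophantine equations in a suitable form. Section 3 builds a machine of sliding pieces for such a system, and Section 4 turns the machine into two polygons. Section 5 proves that every dissection with few pieces must operate the machine as intended. The reason is that, seen from far away, the polygons are trees, and the angles between different intended pieces in one tree do not occur in the other.

The staircase is the classical step dissection; see [7]. Representing variables by sliding pieces follows the packing reductions of Abrahamsen, Miltzow and Seiferth [2]. Bosboom et al. [3] use long thin connections to force separate pieces.

## 2. Arithmetic with unit fractions

A *system* is a finite list of constraints on real variables, of two kinds:

- $\mathrm{Add}(s,t,u)$ means $s+t=u$.
- $\mathrm{Mul}_b(s,z,u)$, for a constant $b\in[0,\frac12]$, means
$$b+s>0,\qquad u=(b+s)z,\qquad\text{and either } z=0 \text{ or } 1/z\in\mathbb Z.$$

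A solution is *strong* if all its values lie in $[0,1]$, and $z>0$ and $b+s\le1$ in every Mul constraint.

We use the Davis–Putnam–Robinson–Matiyasevich theorem [4, 8]: for every recursively enumerable set $S$ of positive integers, there is an integer polynomial $F$ such that $a\in S$ if and only if $F(a,n_1,\dots,n_l)=0$ for some positive integers $n_1,\dots,n_l$.

**Lemma 3.** There is a system $\Sigma(\beta)$, fixed except that some of its constants $b$ equal a parameter $\beta$ and the rest equal $0$, such that for every integer $a\ge 2$:

- if $a\in S$, then $\Sigma(1/a)$ has a strong solution;
- if $\Sigma(1/a)$ has a solution, then $a\in S$.

The system includes a variable $o$ and the constraint $\mathrm{Add}(o,o,o)$, which forces $o=0$.

*Proof.* For $D\ge\deg F$, consider the integer polynomial
$$E=z_0(\beta z_1\cdots z_l)^D\,F(1/\beta,1/z_1,\dots,1/z_l).$$
Write $E=E^+-E^-$, where each of $E^\pm$ is a sum of monomials with coefficient $1$, with repetition allowed. Each monomial is $z_0$ times a product of factors from $\{\beta,z_1,\dots,z_l\}$.

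Take variables $o,z_0,\dots,z_l$ and impose $\mathrm{Add}(o,o,o)$. For $0\le i\le l$ impose $\mathrm{Mul}_0(z_i,z_i,w_i)$ with a new variable $w_i$. This forces $z_i=1/n_i$ for a positive integer $n_i$.

Build each monomial from $z_0$, one factor at a time, using new variables. The constraint $\mathrm{Mul}_0(z_i,M,M')$ gives $M'=z_iM$, and $\mathrm{Mul}_\beta(o,M,M')$ gives $M'=\beta M$. Form $E^+$ and $E^-$ by Add constraints, starting from $o$. Finally impose $\mathrm{Add}(E^+,o,E^-)$.

For $\beta=1/a$, any solution gives $F(a,n_1,\dots,n_l)=0$. Conversely, given a positive integer zero of $F(a,\cdot)$, put $z_i=1/n_i$, with $n_0$ larger than the number of monomials. Every partial product is a unit fraction at most $1/n_0$, and every partial sum is at most $1$. This solution is strong. ∎

## 3. The machine

First enlarge the system. For each constraint $\mathrm{Mul}_b(s,z,u)$, introduce new variables $\bar s,p,q,r$ and the constraints
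$$\mathrm{Add}(s,\bar s,o),\qquad \mathrm{Add}(z,r,u). \tag{1}$$
Then add the redundant constraint $\mathrm{Add}(w,o,w)$ for every variable $w$.

### 3.1 Sliders, windows and wires

The machine has two *states* $\sigma\in\{0,1\}$, one for each polygon. It consists of *sliders*. Each slider has its own coordinate system, a large integer length $L$ to be chosen later, and a polygon $H^\sigma$ in each state, called its *housing*.

A housing has *windows*. A window is a rectangle
$$[m-10,m+10]\times[j,j+1],$$
labelled *left* or *right*. We call $m$ its *centre* and $j$ its *level*. Windows belonging to different states count as different windows. A *wire* pairs a left window with a right window of the same state. Every window will belong to exactly one wire.

**Horizontal sliders.** Each variable has a horizontal slider with some number $h\ge2$ of *lanes*
$$[100j,\;L-200j]\times[j,j+1],\qquad 0\le j<h.$$
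In each state, each end of each lane is *open* or *closed*. An open end has a window of level $j$ centred at that end, labelled left or right accordingly. The housing $H^\sigma$ is the union of the lanes and the windows of state $\sigma$. The *strip* of this slider is $0\le y\le h$.

**Vertical sliders.** A vertical slider for $\mathrm{Mul}_b(s,z,u)$ has five left windows in each state:

| name | $p$ | $q$ | reading | $r$ | $z$ |
|---|---|---|---|---|---|
| level $j$ | $0$ | $3$ | $4$ | $5$ | $L-1$ |
| centre $m$ | $-6$ | $-3$ | $-b$ | $3$ | $6$ |

In both states, its housing is the union of
$$[-\tfrac12,0]\times[1,3],\qquad [-1,0]\times[6,L-1],$$
and the parts of the five windows lying in $x\le0$. Its *strip* is $-1\le x\le0$.

**Gadgets.** Each constraint has a gadget. Every lane end mentioned below is a new end of the slider of the named variable.

- For $\mathrm{Add}(s,t,u)$, use a right end of $s$ open only in state 1, a right end of $t$ open only in state 0, and a left end of $u$ open in both states. In each state, wire the two windows together.
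- For $\mathrm{Mul}_b(s,z,u)$, use a new vertical slider. For each $w\in\{p,q,r,z\}$, use a right end of $w$ open in both states, and in each state wire it to the window named $w$. Wire the reading window of state 0 to a right end of $s$ open only in state 0. Wire the reading window of state 1 to a right end of $\bar s$ open only in state 1.

With each gadget we also install its *twin*, obtained by reflecting left and right and exchanging the two states. The twin uses new ends of the same horizontal sliders. For Mul, it has its own mirrored vertical slider.

Because of the twins, each variable uses equally many left and right ends. This number is its $h$, and the redundant constraints ensure $h\ge2$. Assign the ends to lanes arbitrarily.

### 3.2 Runs

A *run* assigns to each slider two regions $X^\sigma\subseteq H^\sigma$, the two positions of its *piston*. The *cap* of a window $K$ of $H^\sigma$ is $(K\cap H^\sigma)\setminus X^\sigma$. We require:

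- **(R1)** $X^1=gX^0$ for an isometry $g$ that preserves the slider's strip.
- **(R2)** $X^\sigma$ contains all of $H^\sigma$ outside its windows.
- **(R3)** When the two windows of a wire are identified by translation, their caps are complementary in that rectangle, up to area zero.

For a window of level $j$ and $0<\eta<1$, let $\ell(\eta)$ be the linear measure of the slice of its cap at height $j+\eta$. The *offset* of the window is
$$d(\eta)=\begin{cases}\ell(\eta)-10&\text{for a left window},\\ 10-\ell(\eta)&\text{for a right window}.\end{cases}$$
In the intended runs, the cut between cap and piston is at $x=m+d(\eta)$. At a closed end we put $d=0$.

By (R3) and Fubini's theorem, *wired windows have equal offsets*. Here and below, identities between slice lengths hold almost everywhere.

**Lemma 4.** If the machine has a run, then $\Sigma(\beta)$ has a solution.

*Proof.* **Horizontal pistons.** In either state, a slice of the piston in lane $j$ has its leftmost point within $10$ of $100j$ and its rightmost point within $10$ of $L-200j$.

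By (R1), $g$ sends $x$ to $\pm x+\text{const}$ and sends $y$ to $y$ or $h-y$. The slices get shorter from one lane to the next in both states, so $g$ preserves $y$. From one lane to the next, the left end moves inward by $100\pm20$ and the right end by $200\pm20$, so $g$ does not reverse $x$.

Thus $g$ is a horizontal translation, by at most $20$ in absolute value. Give each variable $w$ the value of this shift. Comparing the lengths of the slices on either side of $x=L/2$ in the two states gives
$$d^1=d^0+w \tag{2}$$
at every lane end of $w$.

**Addition.** In the gadget for $\mathrm{Add}(s,t,u)$, equation (2) gives $d^1=s$ at the end of $s$ and $d^0=-t$ at the end of $t$. The wires carry these offsets to the end of $u$, where (2) gives $u=s+t$. Hence all Add constraints hold. In particular $o=0$, and (1) gives $\bar s=-s$ and $u=z+r$.

**Multiplication.** Consider the gadget for $\mathrm{Mul}_b(s,z,u)$ and put $c=b+s$. Let $\rho^\sigma(y)$ be the length of the slice of its vertical piston at height $y$. In a window of centre $m$ we have $\rho^\sigma=-m-d^\sigma$. By (2), the reading window has offset $-s$ in both states. So in both states
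$$\rho^\sigma=\begin{cases}0&\text{outside }[0,L],\\ 1/2&\text{on }(1,3),\\ c&\text{on }(4,5),\\ 1&\text{on }(6,L-1).\end{cases} \tag{3}$$
Also by (2), $\rho^0-\rho^1=w$ at the heights of the window named $w$.

The piston is connected and has points at heights $2$ and $7$, so it has a point at height $4.5$. It is the closure of its interior, so it has positive area in $4<y<5$. Therefore $c>0$.

The isometry $g$ sends $y$ to $v+y$ or to $v-y$, for some $v$. Suppose the latter, so that $\rho^1(y)=\rho^0(v-y)$. Then $\rho^1=1$ on $(v-L+1,v-6)$, which forces $v\ge L-1$. Also $\rho^1=1/2$ on $(v-3,v-1)$, an interval of length $2$ above height $L-4$. But above that height, $\rho^1\in\{0,1\}$ outside $[L-1,L]$. This is a contradiction.

Hence $\rho^1(y)=\rho^0(y-v)$. Both functions equal $1$ on $(6,L-1)$ and vanish above $L$, so $|v|\le1$. For $y>4$ we have
$$\Delta(y):=\rho^0(y)-\rho^0(y-v)=r\,\mathbf 1_{(5,6)}(y)+z\,\mathbf 1_{(L-1,L)}(y). \tag{4}$$
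Now use the identity
$$\int_{y_0}^\infty\Delta=-\int_{y_0-v}^{y_0}\rho^0 .$$
Taking $y_0=8$ gives $z=-v$. Taking $y_0=5$ if $v\ge0$, or $y_0=4$ if $v<0$, gives $r+z=-cv$. Thus $u=cz$.

Finally, suppose $z\ne0$. For almost every $y\in(8,9)$, equation (4) shows that
$$\sum_{i\ge0}\Delta(y+i|v|)$$
is an integer multiple of $z$. The sum telescopes to $-\rho^0(y-v)=-1$ if $v>0$, and to $\rho^0(y)=1$ if $v<0$. Hence $1/z\in\mathbb Z$, and the Mul constraint holds. ∎

**Lemma 5.** If $\Sigma(\beta)$ has a strong solution, there is a run in which every piston is a simple orthogonal polygon that moves by a translation. In this run all offsets are step functions with $|d|\le7$. Up to endpoints, the slices of a cap are $[m-10,m+d]$ in a left window and $[m+d,m+10]$ in a right window.

*Proof.* Consider $\mathrm{Mul}_b(s,z,u)$, with $z=1/n$ and $c=b+s\in(0,1]$. Associate with the windows $p,q,r,z$ the respective pairs
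$$(\alpha,\alpha')=(0,\tfrac12),\quad(\tfrac12,c),\quad(c,1),\quad(1,0).$$
Give each of these variables the value $(\alpha-\alpha')/n$, which agrees with $z=1/n$. Put $\bar s=-s$. Then (1) holds, and all values lie in $[-1,1]$.

Define $\rho^\sigma$ by (3) and, in these four windows, by
$$\rho^\sigma(j+\eta)=\alpha+(\alpha'-\alpha)\,\frac{\lfloor n\eta\rfloor+\sigma}{n}.$$
In both states the value just below such a window is $\alpha$ and the value just above it is $\alpha'$. It follows that $\rho^1(y)=\rho^0(y+1/n)$, apart from finitely many heights.

Let $X^\sigma$ be the closure of $\{(x,y):-\rho^\sigma(y)<x<0\}$. The step function $\rho^0$ is positive precisely between heights $1/n$ and $L$. So $X^0$ is a simple orthogonal polygon, and $X^1=X^0-(0,1/n)$.

Give each window of this slider, and the window wired to it, the offset $d^\sigma=-m-\rho^\sigma$. Then $|d^\sigma|\le7$, and (2) holds at all six lane ends of the gadget.

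For $\mathrm{Add}(s,t,u)$, give the ends of $s,t,u$ the offsets
$$(d^0,d^1)=(0,s),\quad(-t,0),\quad(-t,s),$$
respectively. In a twin gadget replace $(d^0,d^1)$ by $(-d^1,-d^0)$, and use the mirrored vertical piston with its states exchanged.

Now (2) holds at every lane end. Define each horizontal piston by the slices
$$[100j+d^\sigma_{\rm left},\;L-200j+d^\sigma_{\rm right}]$$
in lane $j$. This is a simple orthogonal polygon, and by (2) it moves by a translation. Wired windows have equal offsets, so their caps are complementary. ∎

## 4. From the machine to two polygons

Let $\kappa$ be the number of sliders plus the number of windows in the machine. Take $3e+1$ disjoint copies of the machine. There will be one intended piece for each slider, one for each window, and one frame. This makes $k=(3e+1)\kappa+1$ pieces.

Give each slider and each window its own power of $4$, denoted $\lambda$, with all window values larger than all slider values. Let $N$ be a large integer, and give each slider length $L=\lambda N$. All choices below, and all thresholds for $N$, are independent of $\beta\in(0,\frac12]$.

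### 4.1 Tags, hubs and links

Give each window a number $\mu\in(0,1)$. Of two windows on the same side of the same housing, the lower must have the larger $\mu$.

The *door* of a right window is the rightmost unit segment of its top side. With the origin at the left end of the door, the window's *tag* is the union of the *bricks*
$$[i\mu,\;i\mu+\omega_i]\times[i,i+1],\qquad 0\le i<2\lambda N,$$
where $\omega_i=1$ for $i<\lambda N$ and $\omega_i=2$ otherwise. For a left window, the door and tag are the mirror images of these. Thus tags lean outward.

Halfway up a tag is an edge of length $1+\mu$, its *marker*. No other edge of the tag has this length. One endpoint of the marker is convex and the other is reflex.

A *hub* is a housing together with the tags of its windows. The *link* of a wire is a single $20\times1$ rectangle, regarded as both windows of the wire, together with their two tags.

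**Lemma 6.** The tags of a hub are pairwise disjoint and meet the housing only in their doors. Hence hubs, like links, are simple polygons. Moreover, let $K$ be a window of a housing $H$, and superimpose its link on the hub so that the rectangle coincides with $K$. Then:

1. the hub meets $K$ exactly in $H\cap K$;
2. the first brick of the link's other tag has interior disjoint from the hub.

*Proof.* Tags on opposite sides diverge. We treat a left window of centre $m$ and level $j$; right windows are handled in the same way.

Its tag lies in $x\le m-9$. Every higher left window has centre $m'\ge m+2.5$, and the housing above height $j+1$ lies in $x\ge m-7.5$. So the tag meets the housing only in its door, and misses all other windows. This gives (1).

Suppose brick $i$ of this tag and brick $i'$ of a higher left tag contain points of equal height. Then $i\ge i'$. The first brick lies in $x\le m-9-i\mu$ and the second in $x\ge m'-11-i'\mu'$. Since $\mu>\mu'$, they are disjoint.

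The brick in (2) is $[m+9,m+10]\times[j+1,j+2]$. On a horizontal slider, the next level of the housing starts at $x\ge m+90$, and the left tags at heights in $(j+1,j+2)$ lie in $x\le m-9$. On a vertical slider, the hub lies in $x\le0$, while $m+9\ge3$. ∎

The *components* of $P^\sigma$ are the hubs of state $\sigma$ and the links of the wires of state $1-\sigma$. Each tag therefore occurs once in each polygon, in a hub in one and in a link in the other.

### 4.2 The frame and the skeleton

Shrink a component by the factor $N$ and let $N\to\infty$. A housing converges to an axis-parallel segment of length $\lambda$. A tag converges to a segment with displacement $(\pm2\lambda\mu,2\lambda)$ from its *root* to its *tip*. In a hub, each root is an endpoint of the housing's segment. In a link, the two roots coincide.

By the ordering of the numbers $\mu$, there are no other intersections, so the limit is a tree. By the choice of the numbers $\lambda$, it has a unique highest point, which is the tip of a tag.

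Choose a large integer $R$, an integer $R'$ greater than $R$ times the total number of components, and small $\nu_0,\nu_1\in(0,\frac12)$. The *frame* is the union of the squares
$$[i,i+1]\times[\varphi(i),\varphi(i)+1],\qquad |i|\le R'N,$$
where $\varphi(i)=\nu_0i$ for $i\le0$ and $\varphi(i)=\nu_1i$ for $i\ge0$. Call its left half *arm 0* and its right half *arm 1*.

Hang the components of $P^\sigma$ from arm $\sigma$ as follows. Number them $1,2,\dots$. Component $i$ uses frame square $-iRN$ if $\sigma=0$, and square $iRN$ if $\sigma=1$. Translate the component so that the top left corner of its highest brick is the midpoint of the bottom side of that square. Let $P^\sigma$ be the union of the frame and these components.

The highest tag meets the frame only in the right half of that bottom side. Indeed, the squares to the right are higher. The square $i$ places to the left is at least $i-\frac12$ to the left of the corner, and descends less than $i/2$ below it. At such depths the tag extends less than $i/2\le i-\frac12$ to the left.

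Take $R$ large enough and $\nu_0,\nu_1$ small enough that the limiting components are disjoint, and that each meets the limiting frame only at its highest tip. Then, for large $N$, each $P^\sigma$ is a simple orthogonal polygon. Furthermore, $P^\sigma/N$ converges in Hausdorff distance, uniformly in $\beta$, to a plane tree $T^\sigma$.

Each tree consists of $k$ *limbs*: the frame, one segment for each slider, and one segment for each tag. Corresponding limbs in $T^0$ and $T^1$ are translates. Different limbs are not congruent, because the segment lengths $\lambda$ and $2\lambda\sqrt{1+\mu^2}$ are all different, and the frame will be bent.

Our conditions on the numbers $\mu,\nu_0,\nu_1$ are open. Perturb these numbers to rationals with the following property.

> **(G)** The horizontal, vertical, tag and arm directions are all distinct. Different unordered pairs of these directions make different angles, measured between lines in $(0,\pi/2]$.

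This is possible because each failure of (G) is one of finitely many nontrivial affine relations, modulo $\pi$, among the inclinations of the tags and arms.

**Lemma 7.** An angle at which two different limbs meet in $T^\sigma$ is not the angle between any two meeting segments of $T^{1-\sigma}$.

*Proof.* A pair of distinct directions that meets in $T^\sigma$ has one of five types:

1. an axis direction and a tag of state $\sigma$;
2. two left tags, or two right tags, of state $\sigma$;
3. a left tag and a right tag of state $1-\sigma$;
4. a tag and arm $\sigma$;
5. the two arms.

Different limbs meet in types 1–4. No such pair appears in the list for $1-\sigma$. Apply (G). ∎

**Lemma 8.** The polygons $P^0$ and $P^1$ have equal area. If $\Sigma(\beta)$ has a strong solution, they have a plain $k$-piece dissection.

*Proof.* The frame, tags, lanes and vertical housings contribute equally to both polygons. Each open lane end adds area $10$, and each link rectangle adds area $20$. Because of the twins, the two states have equally many open ends and equally many wires.

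Given a strong solution, use the run of Lemma 5 in each copy of the machine. The pieces are the frame, the pistons, and, for each window, the closure of its cap together with its tag. Since $|d|\le7$, a cap contains the unit square below its door. So all pieces are simple orthogonal polygons.

A hub is partitioned by its piston and its tagged caps. By (R3), a link is partitioned by translates of the two tagged caps of its wire. Each piece is used once in each polygon. ∎

## 5. Every small dissection operates the machine

**Lemma 9.** There is $N_0$ such that the following holds for all $N\ge N_0$ and all $\beta\in(0,\frac12]$. If $P^0$ has a dissection into $P^1$ with at most $k+e$ pieces, then some copy of the machine has a run.

*Proof.* Suppose not, and take a sequence of counterexamples with $N\to\infty$. We will find a run in all sufficiently late members of a subsequence.

Write $A_i^0$ and $A_i^1=g_iA_i^0$ for the two positions of piece $i$. The nonempty compact subsets of a closed disk form a compact space in the Hausdorff metric. So we may pass to a subsequence in which:

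- the number of pieces is constant;
- each $A_i^\sigma/N$ converges to a compact set $B_i^\sigma$;
- each rescaled isometry $x\mapsto g_i(Nx)/N$ converges.

The sets $B_i^\sigma$ are connected, and their union is $T^\sigma$. The limiting isometry of piece $i$ takes $B_i^0$ to $B_i^1$.

**Step 1: in some copy, the pieces correspond to the limbs.**

A compact connected subset of a finite tree is a point or a subtree. If $B_i^\sigma$ were not contained in one limb, it would contain segments of two different limbs with a common endpoint. Their congruent copies in $B_i^{1-\sigma}$ would contradict Lemma 7. So we can assign each $B_i^\sigma$ to a limb containing it.

Different limbs share at most one point, so every limb receives at least one set in each state. Call a limb *crowded* in a state if it receives more than one. In each state at most $e$ limbs are crowded, and together they receive at most $2e$ sets. An uncrowded limb equals its assigned set, since that set is closed and contains all but finitely many points of the limb.

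Call a limb *good* if it is uncrowded in both states and receives the same piece in both. Suppose a limb is uncrowded in state 0 and equals $B_i^0$. If $B_i^1$ is assigned to an uncrowded limb, the two limbs are congruent. They are then the same limb, which is good.

Thus at most $e+2e$ limbs are not good. Among the $3e+1$ copies of the machine, there is one whose limbs are all good. From now on we consider only this copy.

Each of its limbs has its own piece, which lies within $o(N)$ of that limb, enlarged by $N$, in both states. Every other piece converges into some other limb. Hence there is $\delta>0$ such that, for large $N$:

- **(i)** Within $\delta N$ of the midpoint of a slider or tag, only its own piece occurs.
- **(ii)** Within $\delta N$ of a link rectangle, only the pieces of its two tags occur.
- **(iii)** Within $\delta N$ of a housing, only the pieces of its slider and its tags occur.

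Decrease $\delta$ so that, in these neighbourhoods, the polygon coincides with the strip or tag, the link, and the hub, respectively.

**Step 2: the isometries are exact.**

Let $g$ be the isometry of the piece of a slider or tag. Its rescaled limit maps the limb in $T^0$ onto the limb in $T^1$, so it maps midpoint to midpoint.

Let $U$ be the open disk of radius $\delta N/2$ about the midpoint in state 0. For large $N$, the disk $gU$ is centred within $o(N)$ of the midpoint in state 1. By (i),
$$g(P^0\cap U)=P^1\cap gU.$$

For a slider, it follows that $g$ maps the two boundary lines of its strip to the two boundary lines of its strip. In the slider's coordinates, this is (R1).

For a tag, $g$ maps the marker to the marker, since no other edge of the tag has that length. It preserves the convex endpoint, the reflex endpoint, and the side on which the polygon lies. Therefore $g$ is exactly the translation between the two occurrences of the tag.

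**Step 3: the pieces of the tags stay in their windows.**

Consider a wire of state $\sigma$, with tags $\tau,\tau'$ and corresponding pieces $C,C'$. Let $K$ be the window of $\tau$, and identify it with the link rectangle. By Step 2, this identification makes the two positions of $C$ coincide.

Near $K$, the piece $C$ is therefore contained in both the link and the hub of $\tau$. By Lemma 6(2), it has no area in the first brick of $\tau'$. Let $\tau''$ be the union of the remaining bricks of $\tau'$.

Work in $P^{1-\sigma}$. The piece $C$ lies within $o(N)$ of $\tau$, so it misses the other components and the top brick of $\tau'$. Since $C$ is the closure of its interior,
$$C\subseteq (K\cup\tau\cup\text{frame})\cup\tau''.$$
The two closed sets on the right can meet only on the top brick of $\tau'$. As $C$ is connected and meets $\tau$, it lies in the first of them.

Thus, away from the tip of $\tau$, we have $C\subseteq K\cup\tau$. In the same way, $C'\subseteq K\cup\tau'$ away from the tip of $\tau'$. By (ii), it follows that:

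- $C$ contains all points of $\tau$ within $\delta N/2$ of $K$, and likewise for $C'$ and $\tau'$;
- $C\cap K$ and $C'\cap K$ partition $K$.

**Step 4: the pieces of the sliders form a run.**

Let $X$ be the piece of a slider in state $\sigma$, and let $H$ be its housing. The piece $X$ lies within $o(N)$ of $H$. It can therefore meet a tag only within $o(N)$ of that tag's root. By Step 3, that part of the tag belongs to the tag's own piece. So $X$ has no area outside $H$. Since $X$ is a region, $X\subseteq H$.

By (iii), $H$ is covered by $X$ and the pieces of its tags. Each tag piece meets $H$ only inside its window. This proves (R2).

By Lemma 6(1), the part $C\cap K$ of a tag piece lies in $H$. The windows of $H$ have disjoint interiors, so
$$C\cap K=(K\cap H)\setminus X$$
up to area zero. The last conclusion of Step 3 is now (R3).

Together with (R1) from Step 2, this gives a run, a contradiction. ∎

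## 6. Proofs of the main results

*Proof of Theorem 1.* Fix one integer $N$ large enough for Sections 3–5. This integer, the system, and the parameters of Section 4 are finitely many data independent of $a$. They can be built into an algorithm, so no effective bound on $N_0$ is needed.

Given $a$, construct $P^0$ and $P^1$ with $\beta=1/a$. These are simple orthogonal polygons with rational vertices and equal area. Scale both by a common denominator to obtain polyominoes $P_a$ and $Q_a$.

If $a\in S$, Lemmas 3 and 8 give a plain $k$-piece dissection. Conversely, suppose there is a dissection with at most $k+e$ pieces. Lemma 9 gives a run, Lemma 4 gives a solution of $\Sigma(1/a)$, and Lemma 3 gives $a\in S$. ∎

*Proof of Corollary 2.* Let $S$ be the halting set, coded in $\{2,3,\dots\}$. Theorem 1 with $e=0$ gives (a), with $k=\kappa+1$, and the hardness in (c).

For (b), put $\varepsilon=1/(6\kappa)$. Given $C$, choose $e$ with $e+1>2C$. The number $k_e=(3e+1)\kappa+1$ is at most $3\kappa(e+1)$, so
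$$(1+\varepsilon)k_e+C<k_e+e+1.$$
An algorithm as in (b) would distinguish the two cases of Theorem 1 and decide $S$.

Now suppose the pieces are simple polygons. For each $V$, the existence of a dissection with at most $k$ pieces and at most $V$ vertices in total is a first-order sentence over the reals. Its unknowns are the vertex coordinates and the entries of the isometries. Such sentences are decidable by Tarski's theorem [9]. Trying $V=1,2,\dots$ shows that the problem is recursively enumerable, which completes (c). A computable bound on $V$ would make it decidable, which proves (d).

Every true statement "$\mathrm{OPT}\le k$" is certified by a finite computation, so ZFC proves it. If ZFC were consistent and also proved every true statement "$\mathrm{OPT}>k$", then enumerating its proofs would decide the problem. This proves (e). ∎

## 7. Remaining questions

Our constant $k$ comes from a universal Diophantine equation, and we have not tried to make it small. Decidability for $k=2$ remains open, as does the case of convex input polygons. The dissections constructed here are unhinged, and it is natural to ask whether the minimum number of pieces in a hinged dissection is also uncomputable. Finally, Corollary 2(b) leaves open whether some larger constant approximation factor can be computed.
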